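\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\sos}{\mathrm{SoS}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\top}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\Bin}{Bin}

\title{Sharp Sum-of-Squares Bounds for\\ Densest $k$-Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

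\begin{document}
\maketitle

\begin{abstract}
Densest $k$-Subgraph asks for the $k$ vertices of a graph that span the most edges. For $k\le\sqrt n$, Jones, Potechin, Rajendran and Xu proved Sum-of-Squares (SoS) lower bounds on $\calG_{n,p}$ that come within any fixed power of $n$ of the log-density threshold. Their bounds hold up to degree $n^\delta$ and satisfy the size constraint approximately.

We treat every polynomial $k$ and impose the size constraint exactly. For $k=n^\alpha$ with $\alpha>1/2$ and $p=n^{-\beta}$, we determine the SoS value together with its leading constant. At every degree between $\omega(1)$ and $o(k^2/(n\log^3n))$ it equals $\frac12pk^2+(\lambda+o(1))\frac12k\sqrt{np}$. Here $\lambda$ is a step function of $(1-\alpha)/(1-\beta)$ with values $2,\sqrt3,\frac53,\frac32,\sqrt2,\dots$. The spectral bound has constant $2$, so SoS improves on it exactly when $\alpha<\beta$. For $k\le\sqrt n$, we reduce the distance to the log-density threshold at degree $D$ to a factor $(D\log^3n)^{1-\alpha}$. We also obtain an integrality gap of $\Omega((n/D)^{1/4}/\log^{5/2}n)$ at every degree $D$.

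The sharp lower bound comes from a planted distribution that controls several breadth-first layers around the dense subgraph. The matching certificate uses the same layers.
\end{abstract}

\section{Introduction}

An instance of Densest $k$-Subgraph consists of a graph $G$ on $n$ vertices and an integer $k$. The task is to find $k$ vertices spanning as many edges as possible. Bhaskara et al.~\cite{BCC10} gave an $O(n^{1/4+\eps})$-approximation by first studying the Erd\H{o}s--R\'enyi graph $\calG_{n,p}$, which remains the main source of conjecturally hard instances. This makes it natural to ask how well the Sum-of-Squares (SoS) hierarchy bounds the densest $k$-subgraph of a random graph.

Write $k=\lfloor n^\alpha\rfloor$, $p=n^{-\beta}$, $q=n^{-\gamma}$ and $d=np$. Jones, Potechin, Rajendran and Xu~\cite{JPRX23} proved that if $\alpha\le1/2$ and $\gamma>\alpha\beta$, then for some $\delta>0$ there is, with high probability, a degree-$n^\delta$ pseudoexpectation with $(1\pm o(1))k$ vertices and $(1\pm o(1))k^2q/2$ edges. They named a tighter slack and an exact size constraint among the remaining problems, and their theorem does not cover $k>\sqrt n$. We address all three points. For $k>\sqrt n$ we find the value of the relaxation asymptotically.

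\subsection{Our contributions}

Let $\sos_D(G)$ be the value of the degree-$D$ relaxation with the exact constraint $\sum_vx_v=k$ (Definition~\ref{def:sos}). For $\tau>0$ put $r=\lceil\tau\rceil-1$ and
\[
\lambda(\tau)=\begin{cases}
2&\text{if }r=0,\\
\sqrt{(r+2)/r}&\text{if }r\ge1\text{ and }r<\tau<r+\frac12,\\
(2r+3)/(2r+1)&\text{if }r\ge1\text{ and }\tau=r+\frac12,\\
(r+2)/(r+1)&\text{if }r\ge1\text{ and }r+\frac12<\tau\le r+1.
\end{cases}
\]

\begin{theorem}\label{thm:main}
Fix $\alpha\in(1/2,1)$ and $\beta\in(0,1)$, and let $\tau=\frac{1-\alpha}{1-\beta}$. If $D\to\infty$ and $D=o(k^2/(n\log^3n))$, then with high probability over $G\sim\calG_{n,p}$,
\[
\sos_D(G)=\frac{pk^2}{2}+\bigl(\lambda(\tau)+o(1)\bigr)\frac{k\sqrt d}{2}.
\]
The lower bound does not need $D\to\infty$. The upper bound holds with $\eps$ in place of $o(1)$ at a constant degree $D_0(\alpha,\beta,\eps)$.
\end{theorem}

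For $\tau\le1/2$ the range of degrees is optimal up to a factor of about $\log^4n$ (Remark~\ref{rem:degree}). Our second theorem covers $k\le\sqrt n$, as well as larger $k$ at higher degrees. Its parameters need not be powers of $n$.

\begin{theorem}\label{thm:logdensity}
There is an absolute constant $C$ with the following property. Let $M=C(D\log n+k^2/n)\log^2n$, and suppose that $M\le k$ and $1/n\le p\le1/M$. With probability at least $1-1/n$ over $G\sim\calG_{n,p}$,
\[
\sos_D(G)\ge\frac{k\,d^{\,a}}{C},\qquad\text{where } a=\frac{\log(k/M)}{\log(n/M)}.
\]
\end{theorem}

\begin{corollary}\label{cor:slack}
Fix $\alpha\in(0,1/2]$, $\beta\in(0,1)$ and $\delta<\min\{\alpha,\beta\}$. For $D\le n^\delta$, with high probability $\sos_D(G)=\Omega\bigl(k^2p^\alpha/(D\log^3n)^{1-\alpha}\bigr)$.
\end{corollary}

Mixing with the uniform distribution on $k$-sets gives every objective value between the average and $\sos_D(G)$. So for $q\ge p$, Corollary~\ref{cor:slack} contains the theorem of~\cite{JPRX23}. The size constraint is now exact, and the requirement $q\le p^\alpha n^{-\eps}$ is relaxed to $q\le c\,p^\alpha/(D\log^3n)^{1-\alpha}$ for a constant $c>0$.

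\begin{corollary}\label{cor:gap}
For every $D$, degree-$D$ SoS has integrality gap $\Omega((n/D)^{1/4}/\log^{5/2}n)$ for Densest $k$-Subgraph.
\end{corollary}

\subsection{The log-density framework and the spectral bound}

The log-density framework~\cite{BCC10} predicts that a $k$-vertex subgraph of average degree below $d^\alpha$ cannot be ruled out efficiently. For $\alpha>1/2$, eigenvalues do better. If $A$ is the adjacency matrix, then $\|A-p\one\one^\T\|\le(2+o(1))\sqrt d$, which certifies that every $k$-set has average degree at most $pk+(2+o(1))\sqrt d$. Theorem~\ref{thm:main} shows that this certificate is asymptotically optimal for SoS when $\alpha\ge\beta$. When $\alpha<\beta$, the neighborhood of a $k$-set is a vanishing fraction of the graph, and SoS can exploit this. Since $kd^\tau\approx n$, the parameter $\tau$ measures how many steps a $k$-set needs to reach the whole graph. Each additional half step lowers the constant.

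\subsection{Our approach}

The lower bounds have two ingredients. The first is a transfer theorem. It turns a planted distribution with bounded low-degree norm into an SoS lower bound, and loses only a factor $1-\eps$ in the objective. It replaces the graph matrix analysis of~\cite{JPRX23} and handles the exact size constraint through duality.

The second ingredient is the planted distribution. For $k>\sqrt n$, the usual one is detected by counting edges. Even with corrected degrees, it is detected by its top eigenvalue once the added average degree exceeds $\sqrt d$. We therefore plant the dense set together with $r$ layers around it, and we suppress the fluctuations in how the other vertices attach to the last layer. The resulting Fourier coefficients are governed by an $(r+1)\times(r+1)$ tridiagonal matrix, and $\lambda(\tau)$ is the value that places its top eigenvalue at $2$.

For the upper bound we apply the spectral inequality to a test vector built from walks that leave the dense set. The needed inequalities hold because counts of non-backtracking walks are nonnegative.

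\subsection{Related work}

\paragraph{Lower bounds for Densest $k$-Subgraph.}
The closest result is~\cite{JPRX23}. Sherali--Adams gaps at the log-density threshold appear in~\cite{BCG12,CM18}. Pang~\cite{Pan21} imposed the exact size constraint for Planted Clique. Potechin and Xu~\cite{PX26} determined the leading constant of the degree-$2$ relaxation for independent set in $\calG_{n,1/2}$. Section~\ref{sec:logdensity} removes small dense subgraphs by conditioning, as Dhawan, Mao and Wein~\cite{DMW23} do for low-degree tests.

\paragraph{From low-degree polynomials to semidefinite programs.}
Pseudocalibration is due to~\cite{BHK16}, and~\cite{LRS15,HKP17} relate semidefinite programs to low-degree matrix polynomials. Kothari and Lin~\cite[Lemma 3.3]{KL26} show that a noisy positive semidefinite function on the uniform cube has a factorization with small Fourier moments. The preprint~\cite{BI26} approximates such a function by a positive semidefinite polynomial, using a factor that is itself smoothed. Appendix~\ref{app:transfer} is a $p$-biased, $L^2$ version of these results. Its recursion on the remainder and its doubling noise times are the scheme of~\cite{KL26}, and we do not claim that method as new.

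\paragraph{Quiet planting and small sets.}
Hiding a structure without creating an outlier eigenvalue is the theme of~\cite{BBK21}. Kunisky and Yu~\cite{KY24} apply it to small-set expansion of regular graphs, under a conjecture on random lifts. Cancelling the Fourier coefficients of graphs with leaves appears in~\cite{KVWX23}. The idea of a layered test vector is due to Kahale~\cite{Kah95}, who showed that small subgraphs of $d$-regular Ramanujan graphs have average degree at most about $1+\sqrt{d-1}$. This agrees with $\lambda(\tau)\to1$ as $\tau\to\infty$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the transfer theorem. Sections~\ref{sec:planting} and~\ref{sec:certificate} prove the lower and upper bounds of Theorem~\ref{thm:main}. Section~\ref{sec:logdensity} proves Theorem~\ref{thm:logdensity} and its corollaries. The proof of the transfer theorem is in Appendix~\ref{app:transfer}.

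\section{Preliminaries}\label{sec:prelim}

\subsection{The Sum-of-Squares algorithm}

Throughout, $D\ge4$ is even and logarithms are natural. Let $\calX=\{x\in\{0,1\}^n:\sum_vx_v=k\}$ and $f_G(x)=\sum_{uv\in E(G)}x_ux_v$.

\begin{definition}[SoS value]\label{def:sos}
A degree-$D$ \emph{pseudoexpectation} is a linear functional $\pE$ on polynomials of degree at most $D$ such that
\[
\pE1=1,\qquad\pE g^2\ge0,\qquad\pE[(x_v^2-x_v)g]=0,\qquad\pE\bigl[(\textstyle\sum_vx_v-k)g\bigr]=0
\]
whenever the argument has degree at most $D$. We let $\sos_D(G)$ be the maximum of $\pE f_G$.
\end{definition}

Consider the restrictions to $\calX$ of polynomials of degree at most $D/2$. Let the vector $\mathbf v(x)\in\mathbb R^N$ list an orthonormal basis of this space under the uniform measure. Then $N\le n^D$, and $|\mathbf v(x)|^2=N$ on $\calX$ by symmetry.

\begin{fact}\label{fact:dual}
If $b\ge\sos_D(G)$, then $b-f_G=\mathbf v^\T Q\mathbf v$ on $\calX$ for some $Q\succeq0$ with $\tr Q\le b$.
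\end{fact}
\begin{proof}
The mean of $\mathbf v^\T Q\mathbf v$ is $\tr Q$. This gives the trace bound and shows that the cone of such functions is closed. If $b-f_G$ lay outside the cone, some functional would be nonnegative on the cone and negative on $b-f_G$. After adding a small multiple of the uniform expectation and normalizing, it would be a pseudoexpectation of value greater than $b$.
\end{proof}

\begin{fact}\label{fact:conc}
Let $Z=\sos_D(G)$ for $G\sim\calG_{n,p}$. For $s>0$,
\[
\Pr[Z\ge\E Z+s]\le e^{-s^2/(2\E Z+2s/3)},\qquad\Pr[Z\le\E Z-s]\le e^{-s^2/(2\E Z)}.
\]
\end{fact}
\begin{proof}
Fix an optimal $\pE$. Deleting an edge $uv$ decreases $Z$ by an amount in $[0,\pE x_ux_v]\subseteq[0,1]$, and these amounts sum to at most $Z$. So $Z$ is self-bounding, and the two inequalities are those of Boucheron, Lugosi and Massart~\cite{BLM00} for self-bounding functions.
\end{proof}

\subsection{$p$-biased Fourier analysis}

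For a set $H$ of pairs let $\chi_H=\prod_{uv\in H}(A_{uv}-p)/\sqrt{p(1-p)}$. These functions form an orthonormal basis under $\calG_{n,p}$. For a matrix-valued function $B$ of the graph, write $\|B\|_j=(\E\|B\|_F^j)^{1/j}$, and let $B^{\le t}$ and $B^{>t}$ be its parts of degree at most $t$ and greater than $t$. The operator $T_z$ multiplies $\chi_H$ by $z^{|H|}$. For $z\in[0,1]$ it averages over resampling each pair with probability $1-z$.

\subsection{Pseudocalibration}

A \emph{planted distribution} $\calP$ is a distribution on pairs $(G,x)$ with $x\in\calX$. The next theorem says that it suffices to bound the size of the pseudocalibrated moments.

\begin{theorem}[Transfer]\label{thm:transfer}
For each $\eps\in(0,1/2]$ there is a constant $C_\eps$ with the following property. Let $L\ge D\log n$ and $t=\lceil C_\eps L\log^2L\rceil$. Suppose that
\begin{equation}\label{eq:quiet}
\sum_{|H|\le t}\bigl(\E_\calP[\varphi(x)\chi_H(G)]\bigr)^2\le e^{2L}
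\end{equation}
for every polynomial $\varphi$ of degree at most $D$ with $|\varphi|\le1$ on $\calX$. Put $m=(1-\eps)\E_\calP f_G(x)+\eps p\binom k2$. Then $\sos_D(G)\ge m-5\sqrt{Lm}-2$ with probability at least $1-e^{-L}$ over $G\sim\calG_{n,p}$.
\end{theorem}

\section{Layered Quiet Planting}\label{sec:planting}

In this section and the next, $\alpha,\beta,\tau,r$ are as in Theorem~\ref{thm:main}, so $k/n=(1+o(1))d^{-\tau}$. Set $\mu=0$ if $r=0$. For $r\ge1$, set $\mu=\sqrt{1+2/r}$, $1$ or $0$ according as $\tau$ is less than, equal to, or greater than $r+\frac12$. In all cases
\begin{equation}\label{eq:lambda}
\lambda:=\lambda(\tau)=1+\frac{1+\mu}{r+1+\mu r}\ge\mu,
\end{equation}
and $\lambda=\mu$ when $r\ge1$ and $\tau<r+\frac12$.

\subsection{Motivation for the layers}

Suppose that the planted set $L_0$ has average degree $\lambda\sqrt d$. Its breadth-first layers $L_0,\dots,L_r$ have sizes about $kd^i=o(n)$. We would like to remove average degree $\mu\sqrt d$ from $L_r$, which is possible only if $p|L_r|\ge\mu\sqrt d$. This explains the three cases for $\mu$. We would also like all remaining vertices to have nearly the same number of neighbors in $L_r$. Then $(A-p\one\one^\T)/\sqrt d$ acts on the normalized layer indicators roughly as the following matrix.

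\begin{lemma}\label{lem:jacobi}
Let $J$ be the tridiagonal matrix indexed by $0,\dots,r$ with off-diagonal entries $1$ and diagonal $(\lambda,0,\dots,0,-\mu)$. For $r=0$ let $J=(2)$. The spectrum of $J$ lies in $[-2,2]$.
\end{lemma}
\begin{proof}
By~\eqref{eq:lambda}, the positive vector with entries $r-i+1+\mu(r-i)$ has eigenvalue $2$. By Perron--Frobenius this is the top eigenvalue. For $r\ge1$, alternating signs and reversing the indices turns $-J$ into the tridiagonal matrix with off-diagonal entries $1$ and diagonal $(\mu,0,\dots,0,-\lambda)$. That matrix is $\preceq J$ because $\mu\le\lambda$.
\end{proof}

To make the Fourier coefficients factor exactly, we write the edge probabilities as a bilinear form in independent vertex variables. Some of these variables are imaginary or formal, which is how negative correlations arise. We then prove that the result is a probability distribution.

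\subsection{The planted distribution}

Fix $\theta\in(1/2,1)$, and let $\omega=(1+\theta)/2$ and $\zeta=1-\omega$. Constants may depend on $\alpha,\beta,\theta$.

\paragraph{Labels.}
Set aside $k$ fixed \emph{reserve} vertices. Every other vertex independently joins
\begin{itemize}
\item the class $L_i$ with probability $\rho_i=\omega(k/n)d^i$, for $0\le i\le r$;
\item the class $Z$ with probability $\zeta$;
\item the class $O$ with the remaining probability $\omega'=\omega-o(1)$.
\end{itemize}
Note that $\rho_rd=n^{\Omega(1)}$ if $\tau<r+1$, and $\rho_rd\to\omega$ if $\tau=r+1$. The labels are \emph{typical} if every class size is within a factor $1\pm1/\log n$ of its mean. This fails with probability $e^{-\Omega(k/\log^2n)}$.

The vertices of $L_1,\dots,L_r$ and $O$ are \emph{owners}. The \emph{parent class} of a vertex in $L_{i+1}$ is $L_i$, and that of a vertex in $O$ is $L_r$. An owner \emph{owns} the pairs joining it to its parent class and to $Z$. No pair has two owners. If $\tau<r+1$, the vertices of $O$ are called \emph{Gaussian}. All other owners are called \emph{linear}.

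\paragraph{Vertex variables.}
Independently of everything else, each non-reserve vertex gets mark $1$ with probability $n^{-2}$, mark $2$ with probability $n^{-2}$, and otherwise no mark. Each owner has a variable $\nu$. These variables are independent given the labels and marks.
\begin{itemize}
\item For a marked owner, $\nu=0$.
\item For an unmarked linear owner, $\nu$ is an indeterminate. Its expectation is the linear functional with $\E1=\E\nu=1$ and $\E\nu^j=0$ for $j\ge2$.
\item For an unmarked Gaussian owner, $\nu=0$ with probability $\eta$, and otherwise $\nu=\sqrt{-1}\,Y$. Here $Y$ has density proportional to $e^{-y^2/(2\theta)}(1-|y|/R)_+$. We choose the constant $R$ so large that $\E Y^2>\theta^2$, and then $\eta>0$ so that $\E\nu^2=-\theta^2$.
\end{itemize}
Each non-reserve vertex has a vector $\xi=(y_1,y_2,e_0,\dots,e_r,g_0,\dots,g_r,b_1,b_2)$. In terms of the indicators of its class,
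\begin{align*}
e_i&=\sqrt{\rho_i}\Bigl(\frac{\one_{L_i}}{\rho_i}-\frac{\one_Z}{\zeta}\Bigr),&
g_i&=\theta\sqrt{\rho_{i+1}}\Bigl(\frac{\nu\one_{L_{i+1}}}{\rho_{i+1}}-\frac{\one_O}{\omega'}\Bigr)\quad(i<r),\\
y_1&=\one_Z,\quad y_2=\frac{\one_{L_r}}{\sqrt{\rho_r}},&
g_r&=\frac{\one_O}{\sqrt{\omega'}}\cdot\begin{cases}\nu&\text{if }\tau<r+1,\\\theta(\nu-1)&\text{if }\tau=r+1.\end{cases}
\end{align*}
The coordinate $b_1$ indicates an owner with mark $1$, and $b_2$ indicates a Gaussian owner with mark $2$. Reserve vertices have $\xi=0$.

\paragraph{Edges.}
Define a symmetric matrix $K$ by
\[
\xi^\T K\xi'=\theta\lambda e_0e_0'-\theta\mu e_re_r'+\sum_{i=0}^r(e_ig_i'+g_ie_i')+\sum_{j=1}^2(y_jb_j'+b_jy_j'),
\]
and put $q_{uv}=p+pd^{-1/2}\xi_u^\T K\xi_v$. Given the labels, the \emph{weight} of a graph $G$ is
\[
\E\prod_{uv\in G}q_{uv}\prod_{uv\notin G}(1-q_{uv}),
\]
where $\E$ is over the marks and the variables $\nu$. The weights are real because $Y$ is symmetric. They sum to $1$, and the weighted mean of $\chi_H$ is the expectation of
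\begin{equation}\label{eq:coef}
X_H:=\prod_{uv\in H}\frac{\xi_u^\T K\xi_v}{\sqrt{n(1-p)}}.
\end{equation}

\begin{definition}[$\calP$]
Sample the labels conditioned on being typical, and sample $G$ according to its weight. Let $x$ indicate the union of $L_0$ with a uniformly random set of $k-|L_0|$ reserve vertices.
\end{definition}

Typical labels have $|L_0|=(\omega+o(1))k\le k$. It remains to check that the weights are nonnegative.

\subsection{Positivity}

\begin{lemma}\label{lem:positive}
For large $n$ and typical labels, every graph has nonnegative weight.
\end{lemma}
\begin{proof}
The mark and the variable $\nu$ of a vertex affect only the pairs that it owns. So the weight is a product of one factor for each unowned pair and one factor for each owner.

On unowned pairs, $q_{uv}$ is a real number in $[0,1]$:
\begin{itemize}
\item inside $L_0$ it is $p+\theta\lambda\sqrt d/(\rho_0n)=o(1)$;
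\item inside $L_r$, for $r\ge1$, it is $p(1-\theta\mu/(\rho_r\sqrt d))$, which is nonnegative because $\mu=0$, or $\rho_r\sqrt d\to\infty$, or $\mu=1$ and $\rho_r\sqrt d\to\omega>\theta$;
\item between $L_i$ and $O$, for $i<r$, it is $p(1-\theta/\omega')>0$;
\item on all other unowned pairs it is $(1+o(1))p$.
\end{itemize}

Now fix an owner $v$. When $v$ is unmarked, its pairs have $q_{uv}=p_u+\nu s_u$. The numbers $p_u$ and $s_u$ are constant on each class. On $Z$ we have $p_u=(1+o(1))p$. On the parent class $p_u=p$, except that $p_u=(1-\theta/\omega+o(1))p$ when $v\in O$ and $\tau=r+1$. The values of $s_u$ are
\[
\begin{array}{l|cc}
&u\text{ in the parent class}&u\in Z\\\hline
v\text{ linear}&(\theta+o(1))/|\text{parent class}|&-(\theta+o(1))/(\zeta n)\\
v\text{ Gaussian}&p/\sqrt{\omega'\rho_rd}&-p\sqrt{\rho_r}/(\zeta\sqrt{\omega'd}).
\end{array}
\]
Relative to the product measure with probabilities $p_u$, the factor of $v$ is
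\[
(1-2n^{-2})h+n^{-2}(h_1+h_2),\qquad h=\E\prod_u(1+\nu a_u),\qquad a_u=\frac{s_u(A_{uv}-p_u)}{p_u(1-p_u)}.
\]
Here $h_j\ge0$ is the likelihood ratio under mark $j$. Let $N_1$ and $N_2$ count the neighbors of $v$ in $Z$ and in the parent class, and let $m_1,m_2$ be their means under that product measure. Put $X=N_1/m_1$ if $v$ is linear, and $X=\max_jN_j/m_j$ if $v$ is Gaussian. Let $\kappa=\sqrt{\omega/\theta}>1$. We show that $h>0$ if $X\le\kappa$, and that $h\ge-e^{O(X)}$ otherwise.

If $v$ is linear, then
\[
h=1+\sum_ua_u\ge1-\theta-o(1)-(\theta+o(1))(X-1).
\]
Both assertions follow because $\theta\kappa<1$.

If $v$ is Gaussian, then $\max_u|a_u|=o(1)$ and $V:=\sum_ua_u^2\le(1+o(1))X/\omega+o(1)$. In particular $|h|\le e^{R^2V/2}$, which gives the second assertion. If $X\le\kappa$, then $V\le1/\theta$ because $\kappa/\omega<1/\theta$. Expanding the logarithm of the product to second order gives
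\[
h=\eta+(1-\eta)\,\E\exp\Bigl(\sqrt{-1}\,Y\sum_ua_u+\tfrac12VY^2\Bigr)+o(1).
\]
The expectation is a positive multiple of a Fourier transform of $e^{-y^2(1/\theta-V)/2}(1-|y|/R)_+$. This is a product of two positive definite functions, so its transform is nonnegative. Hence $h\ge\eta-o(1)>0$.

Finally, suppose that $X>\kappa$, and let $j$ be an index attaining $X$. Then $m_j=n^{\Omega(1)}$, and mark $j$ multiplies the probabilities on the corresponding class by $1+c$ with $c=\Theta(m_j^{-1/2})$. Therefore
\[
\log h_j\ge(1-o(1))cN_j-(1+o(1))cm_j=\Omega(X\sqrt{m_j}).
\]
So $n^{-2}h_j$ exceeds $e^{O(X)}$, and the factor of $v$ is positive.
\end{proof}

\subsection{Bounding the Fourier coefficients}

In this subsection the labels are independent and are not conditioned on being typical. Let $z_v=\one[v\in L_0]$ and $z^I=\prod_{v\in I}z_v$.

\begin{lemma}\label{lem:lowdegree}
If $t=o(k^2/n)$, then for every set $I$ of non-reserve vertices,
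\[
\Bigl(\sum_{|H|\le t}(\E[z^IX_H])^2\Bigr)^{1/2}\le C^{|I|+1}.
\]
\end{lemma}

We first record the moments of $\xi$.

\begin{claim}\label{claim:moments}
Let $\xi$ be the vector of an unmarked vertex, and let $\Sigma=\E\xi\xi^\T$.
\begin{enumerate}
\item $\E\xi$ is bounded and vanishes outside the coordinates $y_1,y_2$.
\item A monomial of degree $j\ge2$ in $\xi$ has expectation at most $C^j\rho_0^{1-j/2}$ in absolute value. For any vertex, conditioned on its label and mark, the bound $C^j\rho_0^{-j/2}$ holds for all $j\ge0$.
\item For some $\theta_1<1$ and all $j$, we have $\|(K\Sigma)^j\|\le C\theta_1^j$.
\end{enumerate}
\end{claim}
\begin{proof}
Part 1 is immediate from the definitions. On a class of probability $\pi\ge\rho_0$, each coordinate is an affine function of $\nu$ with coefficients $O(\pi^{-1/2})$. Since $|\E\nu^j|\le C^j$, part 2 follows.

For part 3, the coordinates $b_1,b_2$ vanish. So $K\Sigma$ has bounded entries and is block triangular, with zero diagonal blocks on the $y$- and $b$-coordinates. It suffices to show that the $(e,g)$-block converges to a matrix of spectral radius less than $1$. Up to $o(1)$, the only nonzero second moments in this block are
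\[
\E e_i^2=1,\qquad\E g_ie_{i+1}=\theta\quad(i<r),\qquad\E g_r^2=-\theta^2.
\]
Take an eigenvector of the limit with eigenvalue $\sigma$. Denote its $e$-coordinates by $u_i$ and its $g$-coordinates by $w_i$, and put $w_{-1}=w_{r+1}=0$. The eigenvalue equations read
\[
\sigma w_i=u_i+\theta w_{i-1},\qquad
\sigma u_i=\theta J_{ii}(u_i+\theta w_{i-1})+\begin{cases}\theta u_{i+1}&\text{if }i<r,\\-\theta^2w_r&\text{if }i=r.\end{cases}
\]
The first equation shows that $w\ne0$. Eliminating $u$ gives $(\sigma^2+\theta^2)w=\theta\sigma Jw$. By Lemma~\ref{lem:jacobi}, $\sigma/\theta+\theta/\sigma\in[-2,2]$, and so $|\sigma|=\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lowdegree}]
Call a vertex \emph{pinned} if it is marked or lies in $I$. Condition on all marks and on the labels of the pinned vertices, and let $w$ be the number of pinned vertices. We show that the conditional expectations satisfy $\sum_{|H|\le t}(\E X_H)^2\le C^{w+1}$. The lemma then follows from the triangle inequality, since $\E C^w\le C^{|I|}(1+2Cn^{-2})^n$. We absorb the factors $(1-p)^{-1/2}$ of~\eqref{eq:coef} into $C$ and $\theta_1$.

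The edges of $H$ split into three kinds of pieces, which we sum over separately.

\emph{Pendant edges.} Suppose an unpinned vertex has degree $1$ and neighbor $v$. By part 1 of Claim~\ref{claim:moments}, averaging over it gives the factor $0$ unless $v$ is marked. If $v$ is marked, it gives a number of size $O(n^{-1/2})$ determined by the conditioning. The sum of the squared factors over all sets of such edges is at most $(1+C/n)^{nw}\le e^{Cw}$. After these edges are removed, every remaining unpinned vertex has degree at least $2$.

\emph{Cycles.} A component that is a cycle on $j$ unpinned vertices contributes $\tr((K\Sigma)^j)\,n^{-j/2}$. There are at most $n^j$ such cycles. So the sum of the squared factors over all sets of cycles is at most $\exp(C\sum_j\theta_1^{2j})=O(1)$.

\emph{Paths.} Call a vertex a \emph{node} if it is pinned or has degree at least $3$. The remaining edges form $s\le t$ paths, possibly closed, whose ends are nodes and whose interior vertices are not. Let $b$ be the number of unpinned nodes, so that $b\le2s/3$. Averaging over the interior of a path with $j$ edges and ends $u,v$ gives $n^{-j/2}\xi_u^\T(K\Sigma)^{j-1}K\xi_v$. Expand these forms in coordinates and apply parts 2 and 3 of the claim. The paths together contribute at most
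\[
C^s\rho_0^{b-s}\prod_{\text{paths}}\theta_1^{j}n^{-j/2}
\]
in absolute value. There are at most $n^b/b!$ choices for the unpinned nodes, and at most $(b+w)^2n^{j-1}$ choices for a path with $j$ edges. With $\Gamma=n\rho_0^2=\Theta(k^2/n)$, the sum of the squared contributions is therefore at most
\[
\sum_{s\le t}\ \sum_{b\le2s/3}\frac{\Gamma^b}{b!}\cdot\frac1{s!}\Bigl(\frac{C(b+w)^2}{\Gamma}\Bigr)^s.
\]
For $s\ge1$ we use $(b+w)^{2s}\le s^{2s}e^{2w}$, $1/s!\le(3/s)^s$ and $1/b!\le3^s/s^b$. Each term is then at most
\[
e^{2w}(9C)^s(s/\Gamma)^{s-b}\le e^{2w}\bigl(9C(t/\Gamma)^{1/3}\bigr)^s.
\]
Since $t=o(\Gamma)$, the sum is $O(e^{2w})$. Multiplying the three bounds completes the proof.
\end{proof}

\subsection{Final lower bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:transfer} with $\eps=1-\theta$ and $L=3D\log n$. Then $t=O(D\log^3n)=o(k^2/n)$.

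Let $\varphi$ have degree at most $D$ and satisfy $|\varphi|\le1$ on $\calX$. For $z$ with $|z|\le k$, let $\psi(z)$ be the mean of $\varphi(x)$ over the random choice of reserve vertices. A product of $j$ distinct reserve variables has mean $\binom{k-|z|}{j}/\binom kj$. So $\psi$ agrees with a multilinear polynomial $\sum_{|I|\le D}\psi_Iz^I$. Since $|\psi(z)|\le1$ whenever $|z|\le k$, M\"obius inversion gives $|\psi_I|\le2^D$. Hence $\sum_I|\psi_I|\le(2n)^D$. By construction,
\[
\E_\calP[\varphi(x)\chi_H(G)]=\E[\psi(z)X_H\mid\text{typical labels}].
\]
For any fixed labels, part 2 of Claim~\ref{claim:moments} bounds the conditional expectation of $X_H$ by $(C/(\rho_0\sqrt n))^{|H|}\le1$. There are at most $n^{2t}$ sets $H$ with $|H|\le t$. By Lemma~\ref{lem:lowdegree}, the square root of the left side of~\eqref{eq:quiet} is at most
\[
2(2n)^D\bigl(C^{D+1}+n^te^{-\Omega(k/\log^2n)}\bigr)\le e^L.
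\]

Pairs meeting the reserve have probability $p$, and pairs inside $L_0$ have probability $p+\theta\lambda\sqrt d/(\omega k)$. Thus
\[
\E_\calP f_G(x)=p\binom k2+(\omega\theta\lambda+o(1))\frac{k\sqrt d}2.
\]
The error term in Theorem~\ref{thm:transfer} is $O\bigl(\sqrt{L(pk^2+k\sqrt d)}\bigr)=o(k\sqrt d)$, because $L=o(k)$. So with high probability $\sos_D(G)\ge pk^2/2+(\omega\theta^2\lambda-o(1))k\sqrt d/2$. Now let $\theta\to1$.
\end{proof}

\section{A Matching Certificate}\label{sec:certificate}

\subsection{Setup}

Let $W=(A-p\one\one^\T)/\sqrt d$. With high probability all degrees are $(1+o(1))d$ and $\|W\|\le2+o(1)$. The norm bound holds whenever $d/\log n\to\infty$~\cite{BBK20}. Fix such a graph and a pseudoexpectation of sufficiently large constant degree. Then
\[
\pE f_G=\frac{pk^2}{2}+\Lambda\,\frac{k\sqrt d}{2},\qquad\text{where }\Lambda=\frac1k\pE\,x^\T Wx.
\]
We must show that $\Lambda\le\lambda+\eps$. For $r=0$ this follows from the norm bound, so assume $r\ge1$.

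An \emph{event} is a $\{0,1\}$-valued function of a bounded number of the variables. An event $g$ equals its own square, so $\pE[gh^2]\ge0$ for polynomials $h$ of bounded degree. We will use auxiliary randomness, and from now on $\pE$ also averages over it. For a vector $w$ of polynomials of bounded degree, let $\|w\|^2=\pE\sum_vw_v^2$. This is a seminorm and satisfies Cauchy--Schwarz. We have $\|Ww\|\le3\|w\|$. Multiplying the entries of $w$ by convex combinations of events does not increase $\|w\|$.

\subsection{Absorbing vertices with many neighbors in the solution}

We will count walks that avoid the solution. Vertices with many neighbors in the solution distort these counts, so we first enlarge the set to be avoided. Below, $\circ$ is the entrywise product.

\begin{lemma}\label{lem:closure}
For every $\eta>0$ there is a random vector $x'\ge x$ of events with $\pE\sum_vx'_v=O_\eta(k)$ and the following property. Let $\Pi=\diag(\one-x')$ and $h_v=(Ax')_v/\deg(v)$. Then $\|h\circ(\Pi W)^mx\|\le\eta\sqrt k$ for $1\le m\le2r$.
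\end{lemma}
\begin{proof}
Let $M$ be a large integer and $x^{(0)}=x$. For $0\le j<M^{2r}$, each vertex $v$ picks a fresh uniformly random neighbor $u$ and sets $x_v^{(j+1)}=x^{(j)}_v\vee x^{(j)}_u$. Each round at most triples $\pE\sum_vx_v^{(j)}$. Let $\Pi_j=\diag(\one-x^{(j)})$. The projections $\Pi_j-\Pi_{j+1}$ are mutually orthogonal.

We choose nested intervals $[a_m,b_m]$ of length $M^{2r-m}$ and vectors $w_m$ with $\|w_m\|\le3^m\sqrt k$. Start from $[0,M^{2r}]$ and $w_0=x$. At step $m$, split the previous interval into $M$ equal parts. By orthogonality, one of them satisfies
\[
\|(\Pi_{a_m}-\Pi_{b_m})Ww_{m-1}\|\le3^m\sqrt{k/M}.
\]
Put $w_m=\Pi_{a_m}Ww_{m-1}$. By induction, $\|(\Pi_iW)^mx-w_m\|\le m3^m\sqrt{k/M}$ for all $i\in[a_m,b_m]$.

The last interval has the form $[j,j+1]$. Take $x'=x^{(j)}$ and let $w=(\Pi_jW)^mx$. Since $(\Pi_j-\Pi_{j+1})\Pi_{j+1}=0$,
\[
\|(\Pi_j-\Pi_{j+1})w\|\le\|w-(\Pi_{j+1}W)^mx\|\le2m3^m\sqrt{k/M}.
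\]
Averaging over the neighbors picked in round $j$ shows that the square of the left side is $\pE\sum_vh_vw_v^2$. This is at least $\|h\circ w\|^2$, because $h_v(1-h_v)$ is a nonnegative combination of events. Take $M$ large.
\end{proof}

\subsection{Counting non-backtracking walks}

Define Chebyshev polynomials by $U_0=1$, $U_1=t$ and $U_{j+1}=tU_j-U_{j-1}$. Put
\[
y=\Pi Wx,\qquad W'=\Pi W\Pi,\qquad c_j=\frac1k\pE\,y^\T U_j(W')y.
\]
From here on, $O(\eta)$ hides constants that depend only on $r$, and absorbs $o(1)$ terms.

\begin{lemma}\label{lem:walks}
We have $c_0\ge1-O(\eta)$, and $c_j\ge-O(\eta)$ for $1\le j\le2r-2$. If $\tau\ge r+\frac12$, then also $c_{2r-1}\ge-\mu-O(\eta)$.
\end{lemma}
\begin{proof}
Let $\hat A=A/\sqrt d$, and let $\hat u_i(v)$ be $d^{-i/2}$ times the sum of $x_{v_0}\prod_{l=1}^i(1-x'_{v_l})$ over non-backtracking walks $v_0,\dots,v_i=v$. Extending a walk by one step gives
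\[
\hat u_1=\Pi\hat Ax,\qquad\hat u_2=\Pi\hat A\hat u_1,\qquad\hat u_{i+1}=\Pi\hat A\hat u_i-\Delta_i\hat u_{i-1}\quad(i\ge2).
\]
Here $\Delta_i$ is diagonal with entries $(\deg(v)(1-h_v)-\one[i\ge3])/d$. Define $u_i$ by the same recursion with $W$ in place of $\hat A$.

The vectors $U_{i-1}(W')y$ satisfy the recursion for $u_i$ with $\Delta_i$ replaced by the identity. Each is a fixed linear combination of the vectors $(\Pi W)^mx$ with $1\le m\le i$. Also $\Delta_i-I=-\diag(h)$ up to an operator of norm $o(1)$. So Lemma~\ref{lem:closure} and induction give $\|u_i-U_{i-1}(W')y\|=O(\eta)\sqrt k$ for $i\le2r$. Hence
\begin{equation}\label{eq:cj}
kc_j=\pE\,x^\T Wu_{j+1}+O(\eta)k\qquad(0\le j\le2r-1).
\end{equation}

Next we replace $W$ by $\hat A$. Let $F$ be a product of $m$ copies of $W$ and boundedly many of the matrices $\Pi,\Delta_i$. Let $\hat F$ be the same product with $\hat A$ in place of $W$. The row and column sums of $\hat A$ are at most $2\sqrt d$, and every entry of $\hat A-W$ is $\sqrt d/n$. So each entry of $F-\hat F$ is a combination of events whose coefficients have total absolute value $O(d^{m/2}/n)$. For any event $g$ we have $0\le\pE[x_ux_vg]\le\pE[x_ux_v]$, and $\sum_{u,v}\pE[x_ux_v]=k^2$. Therefore
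\begin{equation}\label{eq:words}
|\pE\,x^\T(F-\hat F)x|=O(kd^{m/2-\tau}),\qquad\|(F-\hat F)x\|^2=O(kd^{m-\tau}).
\end{equation}
The expression $x^\T Wu_{j+1}$ is a signed sum of terms $x^\T Fx$ with $m\le j+2$. If $j+2<2\tau$, it follows that $\pE\,x^\T Wu_{j+1}=\pE\,x^\T\hat A\hat u_{j+1}+o(k)$. The polynomial $x^\T\hat A\hat u_{j+1}$ is a nonnegative combination of events. For $j=0$ we have more:
\[
\pE\,x^\T\hat A\hat u_1=\frac1d\pE\sum_v(1-x_v')(Ax)_v^2\ge\frac1d\pE\bigl[x^\T A\one-x^\T Ax'\bigr]=(1-o(1))k.
\]
The last step uses $\pE\,x^\T Ax'\le3\sqrt d\,\|x\|\|x'\|+pk\,\pE\sum_vx'_v=o(kd)$. By~\eqref{eq:cj}, this proves the lemma except when $j=2r-1$ and $\tau=r+\frac12$.

In that case $\mu=1$, and the only term not handled by~\eqref{eq:words} is $+w^\T Ww$ with $w=(\Pi W)^rx$. Let $\hat w=(\Pi\hat A)^rx$. By~\eqref{eq:words}, $\|w-\hat w\|=o(\sqrt k)$. Thus
\[
\pE\,w^\T Ww=\pE\,\hat w^\T\hat A\hat w-\frac{\sqrt d}{n}\pE(\one^\T\hat w)^2+o(k).
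\]
Counting walks gives $\pE(\one^\T\hat w)^2\le(1+o(1))d^rk^2$. So replacing $W$ by $\hat A$ in this term costs at most $(1+o(1))k$, as required.
\end{proof}

\subsection{Final upper bound}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $R=U_r+\mu U_{r-1}$. Since $U_j(\pm2)=(\pm1)^j(j+1)$, we have $|R(\pm2)|=r+1\pm\mu r>0$. We use the standard identities
\[
U_aU_b=U_{a+b}+U_{a+b-2}+\dots+U_{|a-b|},\qquad\frac{U_i(2)-U_i(t)}{2-t}=\sum_{j<i}(i-j)U_j(t).
\]
The first gives $R^2=\sum_{i\le2r}w_iU_i$ with $w_i\ge0$ and $w_{2r}=1$.

Let $P$ be the polynomial $(1-R(t)/R(2))/(2-t)$, and consider the test vector $\phi=x+P(W')y$. Then $\|\phi\|=O(\sqrt k)$, so $\pE\,\phi^\T(2I-W)\phi\ge-o(k)$. Expanding with $\Pi x=0$ gives
\[
\Lambda k\le2k-\pE\,y^\T Q(W')y+o(k),\qquad Q=2P-(2-t)P^2=\frac{1-R(t)^2/R(2)^2}{2-t}.
\]
By the second identity, this says
\begin{equation}\label{eq:plus}
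R(2)^2\Lambda\le2R(2)^2-\sum_iw_i\sum_{j<i}(i-j)c_j+o(1).
\end{equation}

Suppose that $\tau\ge r+\frac12$. The coefficient of $c_{2r-1}$ in the double sum is $1$, and that of $c_0$ is $\sum_iiw_i=R(2)^2-\sum_iw_i$. Also $\sum_iw_i=r+1+2\mu r+\mu^2r=(1+\mu)R(2)-\mu$. Lemma~\ref{lem:walks} now gives $\Lambda\le1+(1+\mu)/R(2)+O(\eta)=\lambda+O(\eta)$.

Suppose that $\tau<r+\frac12$. The argument for~\eqref{eq:plus}, applied to $-W$ and $R(-t)$, gives
\[
-R(-2)^2\Lambda\le2R(-2)^2-\sum_iw_i\sum_{j<i}(-1)^{i-j}(i-j)c_j+o(1).
\]
Add this to~\eqref{eq:plus}. The terms with $i-j$ odd cancel, and these include the only term with $c_{2r-1}$. By Lemma~\ref{lem:walks},
\[
4\mu r(r+1)\Lambda\le4\bigl((r+1)^2+\mu^2r^2\bigr)-2\sum_{i\text{ even}}iw_i+O(\eta).
\]
Here $\sum_{i\text{ even}}iw_i=r(r+1)+\mu^2r(r-1)$ and $\mu^2r=r+2$. So the right side is $4(r+1)(r+2)+O(\eta)$, and $\Lambda\le\mu+O(\eta)=\lambda+O(\eta)$.

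The degree used depends only on $r$ and $\eta$, and $\eta>0$ was arbitrary.
\end{proof}

\begin{remark}[Range of degrees]\label{rem:degree}
Let $\tau\le1/2$, and suppose that $D\le k$ and $Dn/(k^2\log n)\to\infty$. Then with high probability $\sos_D(G)\le pk^2/2+o(k\sqrt d)$. Indeed, put $s=D/2$. The numbers $\pE[\prod_{v\in S}x_v]/\binom ks$ form a probability distribution on $s$-sets $S$. Under it, $S$ spans $\pE f_G\cdot\binom s2/\binom k2$ edges on average. By Bernstein's inequality and a union bound, every $s$-set spans at most $p\binom s2+O(s\sqrt{sp\log n}+s\log n)$ edges. So $\pE f_G\le p\binom k2+O(k^2\sqrt{p\log n/s}+k^2\log n/s)$. Both error terms are $o(k\sqrt d)$, since $k\sqrt d=\Omega(n)$.
\end{remark}

\section{The Log-Density Regime}\label{sec:logdensity}

\begin{proof}[Proof of Theorem~\ref{thm:logdensity}]
We apply Theorem~\ref{thm:transfer} with $\eps=1/2$ and $L=D\log n+k^2/n$. If $C$ is large, then $2t\le M$. Note that $0\le a\le1/2$. Let $c=1/200$ and $q=c(pM)^a/M$, so that $qk=cd^a$.

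Choose $x\in\calX$ uniformly, and let $\Gamma$ contain each pair inside $x$ independently with probability $q$. Consider a set $H$ of $s\ge1$ pairs that covers $v\le M$ vertices. Put $X=(n/M)^v(pM)^s$, and call $H$ \emph{bad} if $X<1$. Since
\[
X=(n/M)^{v-s}d^s\ge(n/M)^{v-s},
\]
a bad set has $s>v$. As $v\le2s$, the number of sets with given $v$ and $s$ is at most $(n/v)^v(27v)^s$. Moreover, $\Pr[H\subseteq\Gamma]\le(k/n)^vq^s$ and $(k/M)^v(qM)^s=c^sX^a$. So the expected number of bad subsets of $\Gamma$ is at most
\[
\sum_{v<s,\ X<1}(27c)^sX^a(v/M)^{s-v}\le\sum_{s\ge1}s(27c)^s<\frac14.
\]
By Chebyshev's inequality, $|\Gamma|\ge\frac q2\binom k2$ with probability at least $3/4$. Condition on this event and on the absence of bad subsets. Let $\calP$ output $x$ and the union of $\Gamma$ with an independent sample of $\calG_{n,p}$.

Given $(x,\Gamma)$, the mean of $\chi_H$ is $((1-p)/p)^{s/2}\one[H\subseteq\Gamma]$. Hence $\E_\calP[\varphi\chi_H]$ vanishes for bad $H$, and is otherwise at most $2(k/n)^v(q/\sqrt p)^s$ in absolute value. The sets that are not bad and have given $v$ and $s$ therefore contribute at most
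\[
4(27c^2)^s\,X^{2a-1}(v/M)^{s-v}
\]
to~\eqref{eq:quiet}. If $s\ge v$, then $X^{2a-1}(v/M)^{s-v}\le1$. If $s<v$, then $X^{2a-1}\le(k^2/(nM))^{v-s}$, and so
\[
X^{2a-1}(v/M)^{s-v}\le\bigl(k^2/(nv)\bigr)^{v-s}\le e^{k^2/n}.
\]
Summing over $v\le2s$ and adding the empty set, the left side of~\eqref{eq:quiet} is at most $1+e^{k^2/n}\le e^{2L}$.

Finally, $m\ge\frac q4\binom k2\ge ckd^a/16$ and $L\le k/C$. For large $C$, Theorem~\ref{thm:transfer} gives $\sos_D(G)\ge m/2\ge kd^a/C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slack}]
Here $M=O(D\log^3n)$, and the hypotheses of Theorem~\ref{thm:logdensity} hold for large $n$. We have $a\log(n/M)=\alpha\log(n/M)-(1-\alpha)\log M-o(1)$ and $d\le n/M$. Hence $d^a=\Omega(d^\alpha/M^{1-\alpha})$. Now use $kd^\alpha\ge k^2p^\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Take $k=\lfloor\sqrt{nD}\rfloor$ and $p=1/k$, so that $M=O(D\log^3n)$. If $M>k$, then $n/D=O(\log^6n)$ and there is nothing to prove. Otherwise $d=(n/M)(M/k)$ and $a\le1/2$, so
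\[
d^a=(k/M)^{1-a}\ge\sqrt{k/M}=\Omega\bigl((n/D)^{1/4}/\log^{3/2}n\bigr).
\]
By a union bound, with high probability every $k$-set spans $O(k\log n)$ edges. Apply Theorem~\ref{thm:logdensity}.
\end{proof}

\section{Conclusion}

For $k=n^\alpha$ with $\alpha>1/2$, the SoS value of Densest $k$-Subgraph on $\calG_{n,n^{-\beta}}$ is now known asymptotically over a polynomial range of degrees. For $\alpha\le1/2$, the lower bound at polylogarithmic degree is within a polylogarithmic factor of the log-density prediction.

Several questions remain. We do not determine the leading constant, or the correct power of $\log n$, when $\alpha\le1/2$, and we prove no upper bound matching Theorem~\ref{thm:logdensity}. We show that $k^2/n$ is essentially the right limit on the degree in Theorem~\ref{thm:main} only for $\tau\le1/2$. Finally, the vertex count is imposed as a polynomial identity, but the edge count is treated as the objective.

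{\footnotesize
\begin{thebibliography}{99}
\bibitem{BBK21} A. Bandeira, J. Banks, D. Kunisky, C. Moore, A. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. COLT 2021.
\bibitem{BHK16} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.
\bibitem{BBK20} F. Benaych-Georges, C. Bordenave, A. Knowles. Spectral radii of sparse random matrices. Ann. Inst. H. Poincar\'e Probab. Statist. 56, 2020.
\bibitem{BCC10} A. Bhaskara, M. Charikar, E. Chlamt\'a\v c, U. Feige, A. Vijayaraghavan. Detecting high log-densities: an $O(n^{1/4})$ approximation for densest $k$-subgraph. STOC 2010.
\bibitem{BCG12} A. Bhaskara, M. Charikar, V. Guruswami, A. Vijayaraghavan, Y. Zhou. Polynomial integrality gaps for strong SDP relaxations of densest $k$-subgraph. SODA 2012.
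\bibitem{BLM00} S. Boucheron, G. Lugosi, P. Massart. A sharp concentration inequality with applications. Random Structures \& Algorithms 16, 2000.
\bibitem{CM18} E. Chlamt\'a\v c, P. Manurangsi. Sherali--Adams integrality gaps matching the log-density threshold. APPROX 2018.
\bibitem{DMW23} A. Dhawan, C. Mao, A. Wein. Detection of dense subhypergraphs by low-degree polynomials. Preprint, 2023.
\bibitem{BI26} Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence. arXiv:2612.35578, 2026.
\bibitem{HKP17} S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer. The power of sum-of-squares for detecting hidden structures. FOCS 2017.
\bibitem{JPRX23} C. Jones, A. Potechin, G. Rajendran, J. Xu. Sum-of-Squares lower bounds for Densest $k$-Subgraph. STOC 2023. arXiv:2303.17506.
\bibitem{Kah95} N. Kahale. Eigenvalues and expansion of regular graphs. J. ACM 42, 1995.
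\bibitem{KL26} P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.
\bibitem{KVWX23} P. Kothari, S. Vempala, A. Wein, J. Xu. Is planted coloring easier than planted clique? COLT 2023.
\bibitem{KY24} D. Kunisky, X. Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. arXiv:2404.17012, 2024.
\bibitem{LRS15} J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
\bibitem{Pan21} S. Pang. SOS lower bound for exact planted clique. CCC 2021.
\bibitem{PX26} A. Potechin, J. Xu. Sharp Lov\'asz-Theta bounds on random graphs. arXiv:2609.30064, 2026.
\end{thebibliography}}

\appendix
\section{Proof of the Transfer Theorem}\label{app:transfer}

The theorem follows from an approximation lemma, which we prove afterwards.

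\begin{lemma}\label{lem:approx}
Let $\eps\in(0,1/2]$ and $L\ge2$. Let $F$ be an $N\times N$ matrix-valued function of the graph with $0\preceq F\preceq I$. There is a matrix-valued polynomial $B$ of degree $O_\eps(L\log^2L)$ with $\|T_{1-\eps}F-B^\T B\|_2\le Ne^{-L}$. The implied constant does not depend on $n$, $N$ or $p$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Assume $m\ge2$, since otherwise there is nothing to prove. Let $Z=\sos_D(G)$ and $b(G)=\max\{Z,m-2\}\le n^2$. By Fact~\ref{fact:dual}, $b(G)-f_G=\mathbf v^\T Q(G)\mathbf v$ on $\calX$ with $0\preceq Q\preceq n^2I$. Write $T=T_{1-\eps}$. Apply Lemma~\ref{lem:approx} to $Q/n^2$ with $5L$ in place of $L$. For suitable $C_\eps$, this gives $B$ of degree at most $t/2$ with $\|TQ-B^\T B\|_2\le n^2Ne^{-5L}$.

Consider the pseudocalibrated moment matrix
\[
\mathbf M=\sum_{|H|\le t}\E_\calP[\mathbf v\mathbf v^\T\chi_H]\,\chi_H.
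\]
The entries of $\mathbf v\mathbf v^\T$ are bounded by $N$, so $\|\mathbf M\|_2\le N^2e^L$ by~\eqref{eq:quiet}. Since $B^\T B$ has degree at most $t$, we have $\E\tr(\mathbf MB^\T B)=\E_\calP|B(G)\mathbf v(x)|^2\ge0$. As $n^2,N\le e^L$,
\[
\E\tr(\mathbf M\,TQ)\ge-n^2N^3e^{-4L}\ge-1.
\]
On the other hand, $f_G$ has degree $1$ in $G$ and $\E_\calP Tf_G=m$. Using~\eqref{eq:quiet} with $\varphi=1$,
\[
\E\tr(\mathbf M\,TQ)=\E_\calP(Tb)^{\le t}-m\le-2+e^L\|b-(m-2)\|_2\le-2+e^{2L}\Pr[Z>m-2]^{1/2}.
\]
Hence $\Pr[Z>m-2]\ge e^{-4L}$. The upper tail in Fact~\ref{fact:conc} now forces $\E Z\ge m-2-\sqrt{8Lm}$. The lower tail gives $Z\ge\min\{\E Z,m\}-\sqrt{2Lm}$ with probability at least $1-e^{-L}$. Since $\sqrt8+\sqrt2<5$, the theorem follows.
\end{proof}

\subsection{Noise acting on a square}

Write $P_s=T_{e^{-s}}$ and $\rho=e^{-s}$. On a function $f=f_0+f_1\chi$ of one coordinate, define
\[
K_0f=f_0+\rho f_1\chi,\qquad K_1f=\sqrt{\rho(1-\rho)}\,f_1\chi,\qquad K_2f=\sqrt{1-\rho}\,f_1.
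\]
Then $P_s(fg)=\rho fg+(1-\rho)\E[fg]=\sum_iK_if\cdot K_ig$. For a string $\iota\in\{0,1,2\}^{\binom n2}$, let $K_\iota^s$ be the tensor product of these operators, and let $|\iota|$ count its nonzero entries. Tensorizing the identity gives
\begin{equation}\label{eq:split}
P_s(B^\T B)=\sum_\iota(K_\iota^sB)^\T(K_\iota^sB).
\end{equation}
Each $K^s_\iota$ sends $\chi_H$ to a multiple of a character of no larger degree, and it does not merge distinct characters. With $\pi=1-e^{-2s}$, it follows that
\begin{equation}\label{eq:binomial}
\sum_{|\iota|=j}\|K_\iota^sB\|_2^2=\sum_H\|\widehat B(H)\|_F^2\,\Pr[\Bin(|H|,\pi)=j].
\end{equation}

\subsection{A factor with a small tail}

Define $\sigma$ by $e^{-3\sigma}=1-\eps$, so that $\sigma<1/4$. Put
\[
\ell=\lceil20L\rceil,\quad s=\sigma/\ell,\quad \bar\imath=\lceil\log_2\ell\rceil+1,\quad\Delta=\lceil200\bar\imath/s\rceil,\quad t_0=\bar\imath\Delta=O_\eps(L\log^2L).
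\]
For a positive semidefinite function $F$, let $\dft(F)=\inf\{\|B^{>t_0}\|_2^2:B^\T B=F\}$, where $B$ may have any number of rows. This quantity is at most $\E\tr F$. It is subadditive, because factors can be stacked. By~\eqref{eq:split} and~\eqref{eq:binomial}, noise does not increase it.

\begin{claim}\label{claim:tail}
If $0\preceq F\preceq cI$ and $0\le j\le\ell$, then $\dft(P_{js}F)\le(3/4)^j\sqrt{Nc\,\E\tr F}$.
\end{claim}
\begin{proof}
We use induction on $j$. By scaling assume $c=1$, and let $w=\E\tr F\le N$. The case $j=0$ is clear. For $j\ge1$, let $B_1=P_sF$ and write $P_sF=B_1^\T B_1+R_0$. Then $R_0=B_1-B_1^2$ satisfies $0\preceq R_0\preceq I/4$ and $\E\tr R_0\le w$. By induction,
\[
\dft(P_{(j-1)s}R_0)\le\tfrac23(3/4)^j\sqrt{Nw}.
\]

Let $i^*$ satisfy $2^{i^*-1}\le j<2^{i^*}$. For $i\le i^*$ we construct $B_i$ with
\begin{equation}\label{eq:invariant}
B_i^\T B_i\preceq I,\qquad\|B_i\|_2^2\le w,\qquad\|B_i^{>i\Delta}\|_2^2\le e^{-6\cdot2^i}w.
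\end{equation}
These hold for $B_1$, since $e^{-2s\Delta}\le e^{-12}$. For $i<i^*$, apply~\eqref{eq:split} to $B_i$ with time $s_i=2^{i-1}s$. Here $\pi=1-e^{-2s_i}\ge s_i$. Let $B_{i+1}$ stack the terms with $|\iota|\le\pi(i+\frac12)\Delta$. Then
\[
P_{s_i}(B_i^\T B_i)=B_{i+1}^\T B_{i+1}+R_i\qquad\text{with }0\preceq R_i\preceq I.
\]
By Chernoff bounds, $\Bin(h,\pi)$ exceeds the cutoff with probability at most
\[
e^{-\pi\Delta/(8(i+1))}\le e^{-12\cdot2^i}
\]
when $h\le i\Delta$. The same bound holds for the probability that it does not exceed the cutoff when $h>(i+1)\Delta$. By~\eqref{eq:binomial}, $B_{i+1}$ satisfies~\eqref{eq:invariant}, and $\E\tr R_i\le2e^{-6\cdot2^i}w$.

Unrolling the construction gives
\[
P_{(j-1)s}(B_1^\T B_1)=P_{(j-2^{i^*-1})s}(B_{i^*}^\T B_{i^*})+\sum_{1\le i<i^*}P_{(j-2^i)s}R_i.
\]
We have $i^*\Delta\le t_0$. So by~\eqref{eq:invariant} and the induction hypothesis, the value of $\dft$ on this function is at most
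\[
e^{-6j}w+\sum_{i\ge1}(3/4)^{j-2^i}e^{-3\cdot2^i}\sqrt{2Nw}\le\tfrac13(3/4)^j\sqrt{Nw}.
\]
Adding the bound for $R_0$ completes the induction.
\end{proof}

\subsection{Truncating the factor}

To control a square in $L^2$, we must truncate its factor in $L^4$.

\begin{claim}\label{claim:L4}
Let $\Psi$ be a real matrix-valued function, and let $u_0=1-(1-e^{-\sigma})^{10}$. For every $t$ there is a real polynomial $B$ of degree at most $t$ with $\|P_\sigma\Psi-B\|_4\le u_0^t\|\Psi\|_4/(1-u_0)$.
\end{claim}
\begin{proof}
We first show that $T_z$ is a contraction on $L^4$ for complex $z$ in the convex hull of $\{1\}\cup\{|z|\le1/3\}$. By Fubini it suffices to treat one coordinate. There $T_z$ is affine in $z$, so it suffices to treat $|z|\le1/3$. Write the function as $a+g$ with $\E g=0$, use $|\cdot|$ for the Frobenius norm, and let $X=2\operatorname{Re}\langle a,g\rangle+|g|^2$. Then $|g|^4\le2X^2+8|a|^2|g|^2$, and so
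\begin{align*}
\E|a+zg|^4&\le|a|^4+10|z|^2|a|^2\E|g|^2+2|z|^4\E|g|^4\\
&\le|a|^4+2|a|^2\E|g|^2+\E X^2=\E|a+g|^4.
\end{align*}

Let $\psi(u)=1-(1-u)^{1/10}$ for $|u|<1$. We can write $(1-u)^{1/10}=cw$ with $c\in[0,1]$, $|w|=2^{1/10}$ and $|\arg w|<\pi/20$. Then $|1-w|<1/3$, so $\psi(u)=(1-c)+c(1-w)$ lies in the convex hull. Thus $u\mapsto T_{\psi(u)}\Psi$ is analytic on the unit disc and bounded in $L^4$ by $\|\Psi\|_4$. Its $j$th Taylor coefficient is real and has norm at most $\|\Psi\|_4$. It has degree at most $j$ because $\psi(0)=0$. Since $\psi(u_0)=e^{-\sigma}$, we can take $B$ to be the Taylor polynomial of order $t$ evaluated at $u_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
By Claim~\ref{claim:tail}, $P_\sigma F=B_0^\T B_0$ with $\|B_0^{>t_0}\|_2^2\le2N(3/4)^\ell$. Let $\Phi$ and $\Psi$ stack the matrices $K_\iota^{2\sigma}B_0$ and $c_\iota K_\iota^\sigma B_0$, respectively, over $|\iota|\le t_0$. Here $c_\iota$ is the scalar with $K_\iota^{2\sigma}=c_\iota P_\sigma K_\iota^\sigma$. With $\rho=e^{-\sigma}$, each entry $1$ of $\iota$ contributes a factor $(1+\rho)/\rho$ to $c_\iota^2$, and each entry $2$ contributes $1+\rho$. Hence $c_\iota^2\le3^{t_0}$. By~\eqref{eq:split},
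\[
\Phi=P_\sigma\Psi,\qquad\Psi^\T\Psi\preceq3^{t_0}I,\qquad T_{1-\eps}F=\Phi^\T\Phi+R\quad\text{with }0\preceq R\preceq I.
\]
By~\eqref{eq:binomial}, $\|R\|_2^2\le\E\tr R\le\|B_0^{>t_0}\|_2^2$. So $\|R\|_2\le Ne^{-L}/2$.

We have $\|\Psi\|_4\le\sqrt N\,3^{t_0/2}$ and $\|\Phi\|_4\le\sqrt N$. Claim~\ref{claim:L4} gives $B$ of degree $O_\eps(t_0)$ with $\|\Phi-B\|_4\le\sqrt Ne^{-L}/6$. Then
\[
\|\Phi^\T\Phi-B^\T B\|_2\le\|\Phi-B\|_4\bigl(\|\Phi\|_4+\|B\|_4\bigr)\le Ne^{-L}/2,
\]
and the lemma follows.
\end{proof}

\end{document}
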